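\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{note}[thm]{Notation}
\newtheorem{conv}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\dbar}{\overline\partial}
\newcommand{\dd}{\mathfrak d}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Qc}{\mathcal Q}
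\newcommand{\Uc}{\mathcal U}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title[The Newlander--Nirenberg theorem on $L^1$ spaces]{The Newlander--Nirenberg Theorem and $\overline\partial$ Homotopy Formulae on $L^1$ Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Newlander--Nirenberg theorem for manifolds modelled on $\ell^1$, or on any space $L^1(\mu)$. Every formally integrable almost complex structure of class $C^{k,\beta}$, $k\ge2$, has holomorphic charts of class $C^{k+1,\beta}$. On balls of complex $L^1$ spaces we also construct homotopy formulae $f=\overline\partial\mathcal H_qf+\mathcal H_{q+1}\overline\partial f$ in every degree. All the estimates are independent of the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Our main result is an integrability theorem in infinitely many variables.

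\begin{thm}\label{Thm::NN}
Let $M$ be a smooth manifold modelled on a real Banach space $L^1(\mu)$, for instance on $\ell^1$ or $L^1[0,1]$. Let $J$ be an almost complex structure on $M$ that is locally of class $C^{k,\beta}$, where $k\ge2$ and $0<\beta<1$. Assume that its Nijenhuis tensor
$$\Nc_J(u,v)=[Ju,Jv]-[u,v]-J[Ju,v]-J[u,Jv]$$
vanishes. Then the following hold.
\begin{enumerate}[(i)]
\item Each $p\in M$ has a neighborhood with a diffeomorphism $\phi$ onto an open subset of the complex Banach space $(T_pM,J_p)$, such that $d\phi\circ J=i\,d\phi$. Thus $(M,J)$ is a complex manifold.
\item The map $\phi$ is locally of class $C^{k+1,\beta}$. It is $C^\infty$ if $J$ is $C^\infty$.
\end{enumerate}
\end{thm}

Derivatives are taken in the sense of Fr\'echet; see Notation~\ref{Note::Holder}. One consequence is the Koszul--Malgrange theorem \cite{KM} over these spaces.

\begin{cor}\label{Cor::KM}
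Let $A$ be a smooth $(0,1)$ form with values in $n\times n$ matrices, defined near $0$ in a complex space $L^1(\mu)$. If $\dbar A+A\wedge A=0$, then near $0$ we have $A=G^{-1}\dbar G$ for a smooth invertible matrix function $G$.
\end{cor}

Our second result is the linear counterpart of Theorem~\ref{Thm::NN}, for forms of every degree. We write $B_r$ for the open ball of radius $r$ about $0$.

\begin{thm}\label{Thm::HT}
Let $X$ be a complex space $L^1(\mu)$ and let $r=1/6$. There are linear operators $\Pc$ and $\Hc_q$, $q\ge1$, taking forms on $B_1$ to forms on $B_r$, with the following properties for all $0<\beta<\alpha<1$.
\begin{enumerate}[(i)]
\item For functions $f\in C^{1,\alpha}(B_1)$ we have $f=\Pc f+\Hc_1\dbar f$ on $B_r$, and $\Pc f$ is holomorphic. For $f\in C^{1,\alpha}(B_1;\wedge^{0,q})$, $q\ge1$, we have $f=\dbar\Hc_qf+\Hc_{q+1}\dbar f$ on $B_r$.
\item $\Hc_q:C^{k,\alpha}(B_1;\wedge^{0,q})\to C^{k,\beta}(B_r;\wedge^{0,q-1})$ is bounded for every $k\ge0$, with a bound independent of $X$.
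\end{enumerate}
\end{thm}

In finite dimensions the integrability theorem is due to Newlander--Nirenberg \cite{NN}. Other proofs, with sharp H\"older regularity, were given by Nijenhuis--Woolf \cite{NW}, Malgrange \cite{Malgrange} and Webster \cite{Webster}. The proof of Nijenhuis--Woolf rests on a homotopy formula for the polydisc. Yao--Zhang \cite{YaoZhang} recently extended that formula to forms of all degrees on general product domains, with optimal Sobolev estimates. The bounds obtained in this way contain one operator norm for each factor, so they give no control when the number of variables tends to infinity. It is natural to ask whether the homotopy formula, and the integrability theorem for which it was made, survive in that limit.

On Banach manifolds, \emph{real analytic} formally integrable structures are integrable; see Belti\c t\u a \cite{Beltita}. For $C^\infty$ structures the statement is false in general. Patyi \cite{Patyi} constructed a Banach space with a smooth closed $(0,1)$ form that is nowhere exact, and from it a smooth formally integrable structure without any holomorphic chart. Some hypothesis on the model space is therefore necessary. In the positive direction, Lempert \cite{LempertII} solved $\dbar u=f$ for closed Lipschitz $(0,1)$ forms on balls of $\ell^1$, and showed that continuity of $f$ is not enough. Defant--Zerhusen \cite{DZ} extended local solvability for $(0,1)$ forms to $\mathcal L_1$-spaces. In higher degrees, local solvability is known for real analytic data \cite{LempertI}, and Yu--Zhang \cite{YuZhang} developed an $L^2$ theory of weak solutions.

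As far as we know, the Newlander--Nirenberg theorem for $C^\infty$ structures had not been proved for any infinite-dimensional Banach space. The same applies to classical local solvability of $\dbar$ for general smooth $(0,q)$ forms with $q\ge2$. Solvability for $q=1$ is not new. We do not reach the lowest regularity of $J$ that is allowed in finite dimensions. For $q\ge2$ we obtain a $C^\infty$ primitive only when all derivatives of the data are bounded on one common ball; see Remark~\ref{Rmk::Smooth}.

Theorem~\ref{Thm::NN} does not follow from Theorem~\ref{Thm::HT}, or from Lempert's theorem, by the usual iterations. The operators $\Hc_q$ gain no derivative, and each application shrinks the ball by a fixed factor. Moreover there is no smoothing by convolution, and $\ell^1$ has no $C^1$ bump function \cite{Kurzweil}. We argue from small scales to large ones instead. A family of approximate charts of radius $\rho$ is encoded by a connection with values in holomorphic vector fields on $B_\rho$, and the error is its curvature. Formal integrability provides such a connection with curvature $O(\rho)$. The main step, Proposition~\ref{Prop::Enlarge}, multiplies the radius by almost $N$ and the curvature by only a small power of $N$. Iterating it from an arbitrarily small scale gives arbitrarily small curvature at a fixed scale.

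Several ingredients come from earlier work. The special role of $\ell^1$ for $\dbar$ was discovered by Lempert. The identity \eqref{Eqn::NW} is the Nijenhuis--Woolf formula, in the operator form used in \cite{YaoZhang}. Connections with values in formal vector fields belong to the formal geometry of Gelfand--Kazhdan \cite{GK}; see also Kapranov \cite{Kapranov}. The weighted norms of Section~\ref{Section::Enlarge} are modelled on Walter's proof of the Cauchy--Kovalevskaya theorem \cite{Walter}.

The proof uses only two properties of the space, listed in Definition~\ref{Defn::Adm}, and gives the following quantitative statement.

\begin{thm}\label{Thm::Quant}
Let $\lambda\ge1$ and $0<\alpha<\frac12$. There are $\eps_0,r_0,C>0$, depending only on $\lambda$ and $\alpha$, with the following property. Let $X$ be a $\lambda$-admissible complex Banach space. Let $J$ be an almost complex structure on $B_1\subset X$ with $\Nc_J=0$ and $\|J-i\|_{C^{2,\alpha}(B_1)}\le\eps\le\eps_0$. Then there is $\phi:B_{r_0}\to X$ such that
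$$d\phi\circ J=i\,d\phi,\qquad\|\phi-\id\|_{C^{1,\alpha}(B_{r_0})}\le C\eps.$$
\end{thm}

In particular, on $\C^n$ with the $\ell^1$ norm the constants do not depend on $n$.

\section{H\"older Spaces and Linearization on $L^1$}

This section fixes the function spaces and isolates the properties of $L^1$ that we need.

\begin{note}\label{Note::Holder}
Products of Banach spaces carry the maximum norm. We write $\Bc(X,Y)$ for the bounded complex linear operators. For a Banach space valued map $g$ on a convex set, and $\rho>0$, put
$$[g]_\alpha=\sup_{x\ne x'}\frac{|g(x)-g(x')|}{\|x-x'\|^\alpha},\qquad|g|_\rho=\sup|g|+\rho^\alpha[g]_\alpha,\qquad\|g\|_{C^{k,\alpha}}=\sum_{j\le k}\sup|\nabla^jg|+[\nabla^kg]_\alpha.$$
A $q$-form takes values in the bounded alternating real $q$-linear maps, with the operator norm. It is a $(0,q)$ form if these maps are conjugate linear in each argument. For a function $g$ we put $\dbar_Jg=\frac12(dg+i\,dg\circ J)$.
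\end{note}

\begin{conv}[Weak exterior derivative]\label{Conv::Weak}
For continuous forms $g,h$, we write $dg=h$ if this holds in the sense of distributions on every finite-dimensional affine subspace. On such a subspace one can mollify, and the mollifications of $g$ and $dg$ converge locally uniformly. Consequently the Leibniz rule, the identity $d^2=0$, and Stokes' formula inside finite-dimensional subspaces remain valid. The operator $d$ is closed under locally uniform limits, and a function with a continuous weak differential is $C^1$.

Our forms will be locally H\"older continuous and will depend holomorphically on a parameter $y$. By Cauchy's estimates, the $y$-derivatives of the mollifications then converge as well.
\end{conv}

\begin{defn}\label{Defn::Adm}
Let $X$ be a complex Banach space with unit sphere $S$. We call $X$ \emph{$\lambda$-admissible} if
\begin{enumerate}[(a)]
\item there is a linear map $\Lambda:\ell^\infty(S)\to X^*$ of norm at most $\lambda$ with $\Lambda(x^*|_S)=x^*$ for all $x^*\in X^*$;
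\item there is a projection $\pi:X^{**}\to X$ of norm at most $\lambda$.
\end{enumerate}
\end{defn}

For $X=\ell^1$, with its standard basis $(e_j)$, one simply takes $(\Lambda g)(w)=\sum_jw_jg(e_j)$.

\begin{lem}\label{Lem::Adm}
\begin{enumerate}[(i)]
\item Every complex space $L^1(\mu)$ is $1$-admissible. A space isomorphic to a complemented subspace of $L^1(\mu)$ is $\lambda$-admissible for some $\lambda$.
\item If $X$ is $\lambda$-admissible, there is a linear map $\Lambda:\ell^\infty(S;X)\to\Bc(X,X)$ of norm at most $\lambda^2$ with $\Lambda(T|_S)=T$ for all $T\in\Bc(X,X)$.
\end{enumerate}
\end{lem}
\begin{proof}
We use two classical facts \cite{Hasumi,Lacey}. First, $L^1(\mu)^*$ is $1$-injective: operators into it extend from subspaces with the same norm. Second, $L^1(\mu)$ is the range of a norm one projection of its bidual. The first fact, applied to the isometric inclusion $X^*\subset\ell^\infty(S)$, gives (a). The second is (b). Both facts pass to complemented subspaces and isomorphic copies, with other constants. This proves (i).

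For $g\in\ell^\infty(S;X)$ and $w\in X$, the map $x^*\mapsto\Lambda(x^*\circ g)(w)$ belongs to $X^{**}$. Define $(\Lambda g)(w)$ as its image under $\pi$. This proves (ii).
\end{proof}

\begin{rem}\label{Rmk::Family}
A family $(g_e)$ that is bounded in $C^{k,\alpha}$, $\alpha>0$, is a $C^{k,\alpha}$ map into $\ell^\infty$, since the Taylor remainders are uniform in $e$. For continuous maps into $\ell^\infty$, holomorphy and weak identities can be tested for each $e$ separately. So $\Lambda$ commutes with derivatives and integrals when it is applied to families with locally uniform H\"older bounds. We apply it only to such families.
\end{rem}

We also need the interior estimate for \emph{functions}, which holds in every Banach space. It is proved in Appendix~\ref{Section::Schauder}.

\begin{prop}\label{Prop::Schauder}
Let $X,Y$ be complex Banach spaces, let $J$ be an almost complex structure on a ball $B\subset X$ of radius $r$, and let $g\in C^{1,\alpha}(B;Y)$, $0<\alpha<1$.
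\begin{enumerate}[(i)]
\item There are $c,C>0$, depending only on $\alpha$, such that $|J-i|_r\le c$ implies
$$r|dg|_r\le C\big(\sup|g|+r|\dbar_Jg|_r\big).$$
Here the left side is taken on the concentric ball of radius $r/2$, and the right side on $B$.
\item If $J$ is locally $C^{k,\beta}$ with $k\ge2$, $0<\beta<1$, and $\dbar_Jg=0$, then $g$ is locally $C^{k+1,\beta}$.
\end{enumerate}
\end{prop}

\section{Homotopy Formulae and the Proof of Theorem~\ref{Thm::HT}}

The idea of this section is used again in the nonlinear problem. Up to homotopy, the derivative in a direction $e$ is a Cauchy integral, which is a bounded operator. The map $\Lambda$ makes this operator linear in $e$. We use only condition (a) of Definition~\ref{Defn::Adm}, and prove Theorem~\ref{Thm::HT} with $r=1/(6\lambda)$.

Let $E_m$ be the space of bounded complex $m$-linear forms on $X$, with $E_0=\C$. Applied to the values of the forms, $\Lambda$ maps $\ell^\infty(S;E_m)$ to $E_{m+1}$ with norm at most $\lambda$. Let $g$ be an $E_m$-valued $(0,q)$ form. For $e\in S$ and $0\le\delta'<\delta\le\frac12$ put
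$$D_e^\delta g(a)=\frac1{2\pi i}\int_{|t|=\delta}g(a+te)\frac{dt}{t^2},\qquad K_e^{\delta,\delta'}g(a)=\frac1\pi\int_{\delta'<|t|<\delta}\iota_eg(a+te)\frac{dA(t)}{t^2}.$$
Here $\iota_e$ is contraction, $dA$ is area, and for $\delta'=0$ we take the principal value. Applying $\Lambda$ in $e$ gives $E_{m+1}$-valued forms $D^\delta g$ and $K^{\delta,\delta'}g$. If $g$ is defined on $B_\rho$, they are defined on $B_{\rho-\delta}$. Let $D^0g$ be the $E_{m+1}$-valued form given by $D^0_eg(a)=\partial_tg(a+te)|_{t=0}$, which is already complex linear in $e$.

\begin{lem}\label{Lem::Linear}
On $C^{k,\alpha}$ we have $\|D^\delta\|\le\lambda/\delta$ and $\|K^{\delta,\delta'}\|\le2\lambda\log(\delta/\delta')$. For $\beta<\alpha$ the operator $K^{\delta,0}:C^{k,\alpha}\to C^{k,\beta}$ is bounded, uniformly in $m$ and $\delta$. On $C^{1,\alpha}$ forms,
\begin{equation}\label{Eqn::Linear}
\dbar D^\delta=D^\delta\dbar,\qquad D^\delta-D^{\delta'}=\dbar K^{\delta,\delta'}+K^{\delta,\delta'}\dbar.
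\end{equation}
\end{lem}
\begin{proof}
The first two bounds are immediate. The third holds because $t^{-2}$ has mean zero on circles and $\|g(\cdot+te)-g\|_{C^{k,\beta}}\le C|t|^{\alpha-\beta}\|g\|_{C^{k,\alpha}}$. Translations commute with $\dbar$, and $(\dbar\iota_e+\iota_e\dbar)g(a+te)=\partial_{\bar t}\,g(a+te)$. So for each $e$, \eqref{Eqn::Linear} is Stokes' formula on the annulus. The case $\delta'=0$ follows by taking a limit. Now apply $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm::HT}]
For an $E_m$-valued $(0,q)$ form $g$ and $0\le\tau\le1$, define scalar forms
$$\langle g\rangle_\tau(z)=\tau^qg(\tau z)[z,\dots,z],\qquad h_\tau g(z)=\tau^{q-1}\iota_zg(\tau z)[z,\dots,z],$$
with $h_\tau=0$ for $q=0$. The square brackets contain the $m$ arguments of $E_m$. They depend holomorphically on $z$, so $\langle\cdot\rangle_\tau$ commutes with $\dbar$. Differentiation gives
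\begin{equation}\label{Eqn::Cartan}
\frac d{d\tau}\langle g\rangle_\tau=\langle D^0g\rangle_\tau+\dbar h_\tau g+h_\tau\dbar g.
\end{equation}

Let $\delta_m=1/(2m)$, $T_m=(D^{\delta_m})^m$ and $T'_m=(D^{\delta_{m+1}})^m$, with $T_0=T_0'=\id$. These operators take forms on $B_1$ to forms on $B_{1/2}$. Telescoping and \eqref{Eqn::Linear} give the Nijenhuis--Woolf formula
\begin{equation}\label{Eqn::NW}
T_m-T'_m=\dbar W_m+W_m\dbar,\qquad W_m=\sum_{j=1}^m(D^{\delta_{m+1}})^{j-1}K^{\delta_m,\delta_{m+1}}(D^{\delta_m})^{m-j}.
\end{equation}
We now imitate Taylor's formula. Put $R_0f=f$, $P_mf=\frac1{m!}\langle T'_mf\rangle_0$, and
\begin{align*}
R_mf&=\int_0^1\frac{(1-\tau)^{m-1}}{(m-1)!}\langle T_mf\rangle_\tau\,d\tau\qquad(m\ge1),\\
H_mf&=\int_0^1\frac{(1-\tau)^{m-1}}{(m-1)!}\langle W_mf\rangle_\tau\,d\tau+\int_0^1\frac{(1-\tau)^m}{m!}\Big(h_\tau T'_mf-\langle K^{\delta_{m+1},0}T'_mf\rangle_\tau\Big)d\tau.
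\end{align*}
The first integral in $H_m$ is omitted for $m=0$. In $R_m$, replace $T_m$ by $T'_m$ using \eqref{Eqn::NW}. Then integrate by parts using \eqref{Eqn::Cartan}, and replace $D^0T_m'$ by $T_{m+1}$ using \eqref{Eqn::Linear}. The result is
\begin{equation}\label{Eqn::Taylor}
R_m-R_{m+1}=P_m+\dbar H_m+H_m\dbar,\qquad m\ge0.
\end{equation}
Note that $P_mf=0$ if $q\ge1$, and that $P_mf$ is a holomorphic polynomial if $q=0$.

By Lemma~\ref{Lem::Linear}, $T_m,T'_m,W_m$ have norms at most $C(m+1)(2\lambda(m+1))^m$ on $C^{k,\alpha}$. Also $(m+1)^m\le e^{m+1}m!$. Therefore the norms of $R_m,P_m,H_m$ from $C^{k,\alpha}(B_1)$ to $C^{k,\beta}(B_r)$ are at most $C(m+1)^{k+2}(2e\lambda r)^m$. Since $2e\lambda r<1$, we can sum \eqref{Eqn::Taylor} over $m$. The theorem follows with $\Pc=\sum P_m$, and with $\Hc_q$ the restriction of $\sum H_m$ to $(0,q)$ forms.
\end{proof}

\begin{rem}\label{Rmk::Smooth}
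If $f$ is closed and all its derivatives are bounded on $B_1$, then $\Hc_qf$ is a $C^\infty$ solution on $B_r$. For an arbitrary smooth closed form, each derivative is bounded near a given point. After rescaling we get a $C^k$ solution for every finite $k$, on a neighborhood that may depend on $k$.
\end{rem}

\section{Enlarging an Almost Flat Connection}\label{Section::Enlarge}

In this section and the next, $X$ is $\lambda$-admissible and $0<\alpha<\frac12$. Constants $c,C$ depend only on $\lambda$ and $\alpha$. Constants $C_N$ may also depend on a parameter $N\ge4$.

For holomorphic vector fields $\xi,\eta$ in a variable $y\in X$, let $[\xi,\eta]=(\partial_y\eta)\xi-(\partial_y\xi)\eta$. Combined with the wedge product, this defines a graded Lie bracket on forms with values in such vector fields.

\begin{defn}
A \emph{connection of radius $\rho$ over $B_b$} is an $X$-valued $1$-form $\Omega(a,y)$ in $a\in B_b$, holomorphic in $y\in B_\rho$, such that the \emph{curvature}
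$$\Theta=d\Omega+\tfrac12[\Omega,\Omega]$$
exists in the weak sense and $|\Omega|_\rho+|\Theta|_\rho<\infty$. The norms are taken on $B_b\times B_\rho$.
\end{defn}

Thus $\Theta$ is the obstruction to solving $dy=\Omega(a,y)$. With $d^\Omega=d+[\Omega,\cdot]$ we have the usual identities $d^\Omega\Theta=0$ and $(d^\Omega)^2=[\Theta,\cdot]$. As motivation, a family of holomorphic charts $y=\phi_a(z)$ with $\phi_a(a)=0$ gives the flat connection $\Omega=(d_a\phi_a)\circ\phi_a^{-1}$. The standard charts $y=z-a$ give $\Omega=-da$.

\begin{prop}[Enlargement]\label{Prop::Enlarge}
There are $0<c<1$ and $C$, and for each $N\ge4$ a number $\eps_N>0$, such that the following holds for all $b,\rho>0$. Let $\Omega$ be a connection of radius $\rho$ over $B_{b+N\rho}$ with $|\Omega+da|_\rho+\rho|\Theta|_\rho\le\eps_N$. Then there are a connection $\Omega^\sharp$ of radius $r=cN\rho/\log N$ over $B_b$, and a map $G\in C^{1,\alpha}(B_b;\Bc(X,X))$, such that $\Omega^\sharp(a,0)=G(a)\Omega(a,0)$ and
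$$|\Omega^\sharp+da|_r+|G-I|_r\le CN^\alpha\log N\,|\Omega+da|_\rho,\qquad|\Theta^\sharp|_r\le CN^\alpha\log^2N\,|\Theta|_\rho.$$
\end{prop}

To prove it we translate $\Omega$ by a vector much longer than $\rho$, in such a way that the result depends holomorphically on the vector. This vector then becomes the new fiber variable. The translation is produced by an evolution equation.

\subsection{Weighted spaces}
Fix $b>0$; no constant will depend on it. Let $\Uc$ be the convex set of all $x=(s,R,a,w,y)\in[0,1]\times\R\times X^3$ with
$$\|a\|<b+R,\qquad\|w\|<1,\qquad\|y\|<R-s,\qquad R<6-s.$$
Here $s$ is time. The auxiliary variable $R$ serves as a smooth substitute for the norm of $X$. Put
$$\delta(x)=\tfrac12(6-s-R),\qquad\mm(x)=\min\big(\delta(x),\,R-s-\|y\|\big),\qquad\kappa=\alpha/2,$$
so that $0<\mm\le\delta\le3$. For two points $x,x'$ we write $\mm_0$ and $\delta_0$ for the smaller of the two values of $\mm$ and of $\delta$.

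A \emph{form on $\Uc$} means an $X$-valued form of degree at most $3$ in the variables $(R,a,w)$, with $s$ and $y$ as parameters. We require it to contain no $d\bar w$ and to be holomorphic in $(w,y)$. All the operations below preserve these requirements. Define
$$\{g\}_p=\sup_{x\ne x'}\mm_0^{p+\alpha}\frac{|g(x)-g(x')|}{\|x-x'\|^\alpha},\qquad\|g\|_p=\sup\mm^p|g|+\{g\}_p,\qquad\|g\|_*=\sup|g|+\{g\}_{-\kappa}.$$
Let $\Xc_p$ ($p\ge0$) and $\Xc_*$ be the corresponding Banach spaces. Only finitely many values of $p$ will occur. To estimate $\|g\|_p$ it suffices to consider pairs with $\|x-x'\|\le\mm_0$, since the other pairs are controlled by $\sup\mm^p|g|$. We have continuous inclusions $\Xc_*\subset\Xc_0\subset\Xc_p\subset\Xc_{p'}$ for $p\le p'$, and products map $\Xc_p\times\Xc_{p'}$ to $\Xc_{p+p'}$.

\begin{lem}\label{Lem::Weights}
Let $\Ic g(s,\cdot)=\int_0^sg(s',\cdot)\,ds'$. The following operators have norm at most $C$:
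$$\partial_y:\Xc_p\to\Xc_{p+1}\ (p\ge0),\quad\partial_y:\Xc_*\to\Xc_{1-\kappa},\quad\Ic:\Xc_{p+1}\to\Xc_p\ (p>0),\quad\Ic:\Xc_{1-\kappa}\to\Xc_*.$$
\end{lem}
\begin{proof}
For $\partial_y$, use Cauchy's formula on circles in $y$ of radius $\mm/2$, or of radius $\mm_0/2$ for a difference. If $g\in\Xc_*$, its oscillation on the first circle is at most $C\mm^\kappa\|g\|_*$.

For $\Ic$, let $\|g\|_{p+1}\le1$, where $p>0$ or $p=-\kappa$. Replacing $s$ by $s-u$, $0\le u\le s$, keeps a point in $\Uc$ and increases $\mm$ by at least $u/2$. Hence $|\Ic g|\le\int_0^1(\mm+u/2)^{-p-1}du\le C\mm^{-\max(p,0)}$. If $x,x'$ have times $s\le s'$, we compare the two integrands at equal values of $u$ and get
$$|\Ic g(x)-\Ic g(x')|\le\|x-x'\|^\alpha\int_0^s(\mm_0+\tfrac u2)^{-p-1-\alpha}du+\int_0^{s'-s}(\mm_0+\tfrac u2)^{-p-1}du.$$
Since $p+\alpha>0$, the last integrand is at most $\mm_0^{-p-\alpha}(u/2)^{\alpha-1}$. So both terms are at most $C\mm_0^{-p-\alpha}\|x-x'\|^\alpha$.
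\end{proof}

\subsection{A homotopy with logarithmic norm}
Let $\sigma=c_0/\log N$, where the small constant $0<c_0<1$ will be chosen independently of $N$. Put
$$\Omega_0=-N(da+s\sigma\,dw),\qquad\dd=d+[\Omega_0,\cdot],\qquad Z_eg=N(\partial_yg)e.$$
Then $\dd^2=0$, and $\dd$ is a derivation of the bracket. The difference $\dd-d$ maps $\Xc_p$ to $\Xc_{p+1}$ with norm at most $C_N$.

Fix $e\in S$. For $(\nu,\psi)\in[0,1]\times\T$, where $\T=\R/2\pi\mathbb Z$, let
$$t=\nu\,\delta(x)\exp(i\psi),\qquad F(\nu,\psi,x)=(s,\,R+\nu\delta(x),\,a+te,\,w,\,y).$$
The map $F$ takes values in $\Uc$. It is $2$-Lipschitz in $x$, and
\begin{equation}\label{Eqn::Margin}
\mm(F)\ge\min(\delta/2,\ \mm+\nu\delta)\ge\tfrac14(\mm+\nu\delta).
\end{equation}
Choose a smooth nondecreasing function $\chi(\nu)$, equal to $0$ for $\nu\le1/(2N)$ and to $1$ for $\nu\ge1/N$. Consider the $1$-form in $(\nu,\psi,R)$, with operator coefficients,
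$$\varkappa=\chi\,\frac{dt}{t^2}+(1-\chi)\frac{dt}t\,Z_e-\frac{d\chi}t.$$
Define, by integration along the fiber,
$$D_eg=\frac1{2\pi i}\int_{\{1\}\times\T}\frac{dt}{t^2}\wedge F^*g,\qquad K_eg=-\frac1{2\pi i}\int_{(0,1]\times\T}\varkappa\wedge F^*g.$$
The fibers are oriented by $d\psi$ and $d\nu\wedge d\psi$, and fiber differentials are written first. Thus $D_e$ preserves the degree and $K_e$ lowers it by one. Both commute with $\partial_y$.

\begin{lem}\label{Lem::Cone}
The following hold uniformly in $e\in S$.
\begin{enumerate}[(i)]
\item $D_e$ and $K_e$ map $\Xc_p\to\Xc_{p+1}$ $(p\ge0)$ and $\Xc_*\to\Xc_{1-\kappa}$, with norms at most $C\log N$.
\item $K_e$ maps $\Xc_p\to\Xc_p$ $(p>0)$ and $\Xc_*\to\Xc_0$, with norms at most $C_N$.
\item If $g$ and $dg$ lie in some $\Xc_p$, then $\dd K_eg+K_e\dd g=D_eg-Z_eg$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $d\delta=-dR/2$, we have $dt/t=d\nu/\nu+i\,d\psi-dR/(2\delta)$ and
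$$F^*g=g_0+\delta\,d\nu\wedge g_1+\nu\delta\,d\psi\wedge g_2+\nu\delta^2\,d\nu\wedge d\psi\wedge g_3.$$
Each $g_j$ is a form in $(R,a,w)$, obtained from the value $g(F)$ by a uniformly bounded linear map that depends only on $(\nu,\psi,e)$. It follows that
\begin{align}
D_eg&=\frac1\delta\int_\T A_0\,g(F)\big|_{\nu=1}\,d\psi,\label{Eqn::Dform}\\
K_eg&=\int_0^1\!\!\int_\T\Big(\frac\chi\nu A_1\,g(F)+\chi'A_2\,g(F)+N(1-\chi)\,\delta\,A_3\,(\partial_yg)(F)\Big)d\psi\,d\nu,\label{Eqn::Kform}
\end{align}
where the $A_j$ are linear maps of the same kind.

By \eqref{Eqn::Margin}, composition with $F(\nu,\psi,\cdot)$ is uniformly bounded on each $\Xc_p$. We have $\int_0^1(\chi/\nu+\chi')\,d\nu\le C\log N$. So the first two terms of \eqref{Eqn::Kform} define operators of norm at most $C\log N$ on $\Xc_p$. Since $N\int_0^1(1-\chi)\,d\nu\le1$, the third term has $\Xc_p$ norm at most $C\|\partial_yg\|_p$. With Lemma~\ref{Lem::Weights} this proves (i) for $K_e$.

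For (ii), only the third term remains to be considered. Suppose $\|\partial_yg\|_{p+1}\le1$, where $p>0$ or $p=-\kappa$. By \eqref{Eqn::Margin} that term is bounded by
$$C_N\int_0^1\delta\,(\mm+\nu\delta)^{-p-1}d\nu\le C_N\mm^{-\max(p,0)}.$$
If $\|x-x'\|\le\mm_0$, then $|\delta(x)-\delta(x')|\le\|x-x'\|\le\delta_0(\|x-x'\|/\mm_0)^\alpha$. So the difference of the values at $x$ and $x'$ is bounded by the same integral, with $\mm_0$ and $\delta_0$, times $(\|x-x'\|/\mm_0)^\alpha$. This proves (ii).

The bound $D_e:\Xc_p\to\Xc_{p+1}$ follows from \eqref{Eqn::Dform} and $\|1/\delta\|_1\le C$. For $\Xc_*$ we need a cancellation. If $g$ has constant coefficients, then on $\nu=1$ we have $dt\wedge F^*g=dt\wedge g'+dt\wedge d\bar t\wedge g''$ with constant forms $g',g''$. The fiber integrals of $t^{-2}dt$ and $t^{-2}dt\wedge d\bar t$ vanish. Hence $\int_\T A_0\,d\psi=0$. Now let $\|g\|_*\le1$ and $h=\delta D_eg$. The circle $F(1,\cdot,x)$ has diameter $2\delta$, and $\mm\ge\delta/4$ on it. Therefore
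$$|h|\le C\delta^\kappa,\qquad|h(x)-h(x')|\le C\delta_0^{\kappa-\alpha}\|x-x'\|^\alpha.$$
Dividing by $\delta$ and using $\delta\ge\mm$, we get $\|D_eg\|_{1-\kappa}\le C$. This completes (i).

For (iii) we may restrict to a finite-dimensional subspace that contains the $R$-direction and the direction $\C e$ in $a$. By mollification we may take $g$ smooth there. We have $F^*\Omega_0=\Omega_0-Ne\,dt$. Since $g$ is holomorphic in $y$, this gives $F^*\dd g=\dd F^*g-dt\wedge Z_eF^*g$. A direct calculation shows
$$d\varkappa=-d\chi\wedge\frac{dt}t\,Z_e=-dt\wedge Z_e\varkappa.$$
Consequently $\dd(\varkappa\wedge F^*g)=-\varkappa\wedge F^*\dd g$. Apply Stokes' formula along the fiber $\Sigma=[\nu_0,1]\times\T$, in the form $\int_\Sigma\dd-\dd\int_\Sigma=\int_{\partial\Sigma}$, and divide by $2\pi i$. The circle $\nu=1$ contributes $D_eg$. For small $\nu_0$, the other circle contributes $-\frac1{2\pi i}\int\frac{dt}t\wedge F^*Z_eg$, which tends locally uniformly to $-Z_eg$ as $\nu_0\to0$. By \eqref{Eqn::Kform} the integrals over $\Sigma$ also converge locally uniformly. This proves (iii).
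\end{proof}

Apply $\Lambda$ in $e$ to the values of $D_eg$ and $K_eg$. We obtain forms $Dg$ and $Kg$ with values in $\Bc(X,X)$. Since $Z_e$ is complex linear in $e$, it is reproduced by $\Lambda$. We evaluate at the coordinate $w$ and define
$$\Kc g=\sigma(Kg)w,\qquad\Dc g=\sigma(Dg)w+\sigma\,dw\wedge Kg.$$
In the last product, the values of $Kg$ act on the values of $dw$. Lemma~\ref{Lem::Cone}, Remark~\ref{Rmk::Family} and the Leibniz rule give
\begin{equation}\label{Eqn::Homotopy}
\dd\Kc+\Kc\dd=\Dc-\sigma Z_w.
\end{equation}
The operator $\Kc$ satisfies the bounds of Lemma~\ref{Lem::Cone}~(ii). The operator $\Dc$ satisfies those of Lemma~\ref{Lem::Cone}~(i), with $Cc_0$ in place of $C\log N$. We now fix $c_0$ so small that
\begin{equation}\label{Eqn::Quarter}
\Ic\Dc\text{ has norm at most }\tfrac14\text{ on }\Xc_*\text{ and on }\Xc_1.
\end{equation}

\subsection{The evolution equation}

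\begin{lem}\label{Lem::Evolution}
There is $\eps'_N>0$ with the following property. Let $\Omega^{\rm in}=-N\,da+\omega^{\rm in}$ be a connection of radius $6$ over $B_{b+6}$, with $|\omega^{\rm in}|_1+|\Theta^{\rm in}|_1\le\eps_N'$. Then there is a $1$-form $\widehat\Omega=-N(da+\sigma dw)+\widehat\omega$ in $(a,w)\in B_b\times B_1$, with parameter $y\in B_1$, such that:
\begin{enumerate}[(i)]
\item $\widehat\Omega$ is holomorphic in $(w,y)$ and contains no $d\bar w$;
\item its pullback to $\{w=0\}$ is $\Omega^{\rm in}$;
\item $|\widehat\omega|_1\le C|\omega^{\rm in}|_1$, and its curvature satisfies $|\widehat\Theta|_1\le C|\Theta^{\rm in}|_1$.
\end{enumerate}
\end{lem}
\begin{proof}
Regard $\omega^{\rm in}$ as a form on $\Uc$ that does not depend on $(s,R,w)$. We solve
\begin{equation}\label{Eqn::Evolution}
\omega=\omega^{\rm in}+\Ic\big(\Dc\omega+\Qc(\omega,\omega)\big),\qquad\Qc(g,g')=[g,\Kc g']+\tfrac12\Kc[g,g'].
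\end{equation}

\emph{Existence.} Let $\Yc$ be the space of $1$-forms $g\in\Xc_*$ with $dg\in\Xc_1$, and let $g,g'\in\Yc$. Then $g$ and $\Kc g'$ lie in $\Xc_0$, while $\partial_yg$, $\partial_y\Kc g'=\Kc\partial_yg'$ and $[g,g']$ lie in $\Xc_{1-\kappa}$. Hence
\begin{equation}\label{Eqn::Qbound}
\|\Qc(g,g')\|_{1-\kappa}\le C_N\|g\|_*\|g'\|_*.
\end{equation}
By \eqref{Eqn::Homotopy},
\begin{align*}
\dd[g,\Kc g']&=[\dd g,\Kc g']-\big[g,(\Dc-\sigma Z_w)g'-\Kc\dd g'\big],\\
\dd\Kc[g,g']&=(\Dc-\sigma Z_w)[g,g']-\Kc\big([\dd g,g']-[g,\dd g']\big).
\end{align*}
Every term on the right lies in $\Xc_2$, with a bilinear bound. So $\Ic\Qc:\Yc\times\Yc\to\Yc$ is bounded.

By \eqref{Eqn::Homotopy} again, $\Dc-\sigma Z_w$ commutes with $\dd$. It follows that $\|d\Dc g-\Dc dg\|_2\le C_N\|g\|_*$, and hence
$$\|d\,\Ic\Dc g\|_1\le\tfrac14\|dg\|_1+C_N\|g\|_*.$$
With this constant $C_N$, give $\Yc$ the complete norm $\|g\|_*+(4C_N)^{-1}\|dg\|_1$. Then $\Ic\Dc$ has norm at most $\frac12$ on $\Yc$. Since $d\omega^{\rm in}=\Theta^{\rm in}-\frac12[\Omega^{\rm in},\Omega^{\rm in}]$, we also have $\|\omega^{\rm in}\|_\Yc\le C_N\eps_N'$. For small $\eps'_N$, the contraction principle gives a solution of \eqref{Eqn::Evolution} with $\|\omega\|_\Yc\le C_N\eps'_N$. After decreasing $\eps_N'$, we get from \eqref{Eqn::Quarter} and \eqref{Eqn::Qbound} that
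\begin{equation}\label{Eqn::OmegaBound}
\|\omega\|_*\le2\|\omega^{\rm in}\|_*\le C|\omega^{\rm in}|_1.
\end{equation}

\emph{Curvature.} Put $\Omega=\Omega_0+\omega$. Its curvature $\Theta=\dd\omega+\frac12[\omega,\omega]$ belongs to $\Xc_1$ and equals $\Theta^{\rm in}$ at $s=0$. The forms $\partial_s\omega$ and $d\partial_s\omega$ are continuous by the estimates above, so $\partial_s\Theta=d^\Omega\partial_s\Omega$. Let $\eta=-N\sigma w+\Kc\omega$. Since $[g,-N\sigma w]=\sigma Z_wg$, formula \eqref{Eqn::Homotopy} gives
$$d^\Omega\eta+\Kc\Theta=-N\sigma\,dw+\sigma Z_w\omega+(\dd\Kc+\Kc\dd)\omega+\Qc(\omega,\omega)=\partial_s\Omega.$$
Thus the evolution is a change of gauge, up to a term that is linear in the curvature. Applying $d^\Omega$ gives $\partial_s\Theta=[\Theta,\eta]+d^\Omega\Kc\Theta$. By \eqref{Eqn::Homotopy} and the Bianchi identity $\dd\Theta=-[\omega,\Theta]$, this reads
$$\partial_s\Theta=\Dc\Theta+[\Theta,\Kc\omega]+[\omega,\Kc\Theta]+\Kc[\omega,\Theta].$$
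The last three terms have $\Xc_2$ norm at most $C_N\|\omega\|_*\|\Theta\|_1$. Integrating in $s$ and using \eqref{Eqn::Quarter}, we obtain, for small $\eps_N'$,
\begin{equation}\label{Eqn::ThetaBound}
\|\Theta\|_1\le2\|\Theta^{\rm in}\|_1\le C|\Theta^{\rm in}|_1.
\end{equation}

Let $\widehat\Omega$ be the pullback of $\Omega$ to $\{s=1,\ R=3,\ \|a\|<b,\ \|y\|<1\}$. On this set $\mm=1$, so (iii) follows from \eqref{Eqn::OmegaBound} and \eqref{Eqn::ThetaBound}. Property (i) holds for all forms on $\Uc$. Finally, $\Kc g$ vanishes at $w=0$ and $\Dc g$ pulls back to zero on $\{w=0\}$. So (ii) follows from \eqref{Eqn::Evolution}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop::Enlarge}]
Substitute $a=N\rho\,\tilde a/6$ and $y=\rho\,\tilde y/6$ in the equation $dy=\Omega$. We get a connection $\Omega^{\rm in}$ of radius $6$ over $B_{\tilde b+6}$, where $\tilde b=6b/(N\rho)$. Its coefficients are those of $N\Omega$, and the coefficients of its curvature are those of $N^2\rho\,\Theta/6$. Hence
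\begin{equation}\label{Eqn::Scale}
|\omega^{\rm in}|_1\le CN^{1+\alpha}|\Omega+da|_\rho,\qquad|\Theta^{\rm in}|_1\le CN^{2+\alpha}\rho\,|\Theta|_\rho.
\end{equation}
For small $\eps_N$, Lemma~\ref{Lem::Evolution} applies. Write $\widehat\omega|_{y=0}=\omega_a+\omega_w\,dw$, where $\omega_a$ is a $1$-form in $\tilde a$ and $\omega_w$ takes values in $\Bc(X,X)$. Then
$$\Pi:=\widehat\Omega|_{y=0}=-N\sigma\,Q\,(dw-\Omega'),\qquad Q=I-\frac{\omega_w}{N\sigma},\qquad\Omega'=-\frac1\sigma Q^{-1}\Big(d\tilde a-\frac{\omega_a}N\Big).$$
We may assume $|Q-I|_1\le\frac12$. We regard $\Omega'$ as a connection with fiber variable $w$.

The form $d\Pi=(\widehat\Theta-\frac12[\widehat\Omega,\widehat\Omega])|_{y=0}$ is $C^{0,\alpha}$. Its mixed component expresses the $\tilde a$-derivative of $Q$ in terms of $d\Pi$ and $\partial_w\omega_a$. So $Q$ is $C^1$, and $Q(\cdot,0)\in C^{1,\alpha}(B_{\tilde b})$. In particular $\Omega'$ has a continuous weak differential.

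For $u\in X$ let $\hat u=(u,\Omega'(u))$, which lies in the kernel of $\Pi$. The form $[\widehat\Omega,\widehat\Omega]|_{y=0}$ vanishes on pairs of such vectors. Evaluating $d\Pi$ on $(\hat u,\hat v)$ in two ways, we find
$$\widehat\Theta|_{y=0}(\hat u,\hat v)=N\sigma\,Q\,\Theta'(u,v).$$
Since $|\Omega'|_1\le C/\sigma$, we conclude that
$$|\sigma\Omega'+d\tilde a|_1+|Q^{-1}-I|_1\le\frac C{N\sigma}|\omega^{\rm in}|_1,\qquad|\Theta'|_1\le\frac C{N\sigma^3}|\Theta^{\rm in}|_1.$$

Return to the variable $a$, and take $rw$ as the fiber variable, where $r=N\sigma\rho/6$. The resulting connection $\Omega^\sharp$ has radius $r$ and the coefficients of $\sigma\Omega'$. Its curvature has the coefficients of $6\sigma\Theta'/(N\rho)$. Put $G=Q(\cdot,0)^{-1}$. Since $r\le N\rho/6$, the estimates follow from \eqref{Eqn::Scale}. Lemma~\ref{Lem::Evolution}~(ii) gives $\Omega^\sharp(a,0)=G(a)\Omega(a,0)$.
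\end{proof}

\section{Proof of Theorems~\ref{Thm::NN} and \ref{Thm::Quant}}

Let $J$ be as in Theorem~\ref{Thm::Quant}, and put $\theta=\frac12(I-iJ)$. This is an invertible $X$-valued $1$-form on $B_1$, with $\theta J=i\theta$ and $\|\theta-da\|_{C^{2,\alpha}}\le\eps$. We call a connection \emph{adapted} if $\Omega(a,0)=-\theta(a)$. Formal integrability enters only through the next lemma.

\begin{lem}\label{Lem::Start}
For every $0<\rho\le1$ there is an adapted connection of radius $\rho$ over $B_1$ with $|\Omega+\theta|_\rho+|\Theta|_\rho\le C_0\eps\rho$. The constant $C_0$ does not depend on $\rho$.
\end{lem}
\begin{proof}
For an $X$-valued real bilinear map $B$, write
$$B(u',v)=\tfrac12\big(B(u,v)-iB(Ju,v)\big),\qquad B(u'',v)=\tfrac12\big(B(u,v)+iB(Ju,v)\big),$$
and likewise in the second argument. From $\theta J=i\theta$ and the formula for $d\theta$ in terms of brackets, we get
\begin{equation}\label{Eqn::Nij}
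4\,d\theta(u'',v'')=\theta(\Nc_J(u,v)).
\end{equation}
Define a $\Bc(X,X)$-valued $1$-form $\Gamma$ by $\Gamma(u)\theta v=\frac12d\theta(u',v')+d\theta(u'',v')$. Then $\|\Gamma\|_{C^{1,\alpha}}\le C\eps$. Since $\Nc_J=0$, we have $d\theta=\Gamma\wedge\theta$. The connection $\Omega=-\theta+\Gamma y$ therefore has curvature
$$\Theta=-d\theta+(d\Gamma)y-\Gamma\wedge(-\theta+\Gamma y)=(d\Gamma-\Gamma\wedge\Gamma)y.$$
The estimate follows.
\end{proof}

\begin{prop}\label{Prop::Step}
There are $N\ge4$ and $\eps_0>0$, depending only on $\lambda$ and $\alpha$, such that the following holds for $\eps\le\eps_0$. Let $b,\rho>0$ with $b+2N\rho\le1$. Let $\Omega$ be an adapted connection of radius $\rho$ over $B_{b+2N\rho}$, with $|\Omega+\the\theta|_\rho\le\eps$ and $|\Theta|_\rho\le\eps$. Then there is an adapted connection $\Omega^+$ of radius $\rho^+=\sqrt N\rho$ over $B_b$ with
$$|\Omega^++\theta|_{\rho^+}\le\eps,\qquad|\Theta^+|_{\rho^+}\le\tfrac12\sqrt N\,|\Theta|_\rho.$$
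\end{prop}
\begin{proof}
We choose $N$ large first, and then $\eps_0$ small. Put $M_N=N^\alpha\log^2N$. Proposition~\ref{Prop::Enlarge} gives $\Omega^\sharp$ and $G$ over $B_{b+N\rho}$, with $\Omega^\sharp(\cdot,0)=-G\theta$ and
$$|\Omega^\sharp+da|_r+|G-I|_r\le CM_N\eps,\qquad|\Theta^\sharp|_r\le CM_N|\Theta|_\rho,\qquad r=\frac{cN\rho}{\log N}.$$

We first estimate $dG$. Let $\Gamma^\sharp=\partial_y\Omega^\sharp(\cdot,0)$. Cauchy's estimates give $r|\Gamma^\sharp|_r\le CM_N\eps$. At $y=0$, the definition of the curvature reads
$$dG\wedge\theta=\Gamma^\sharp\wedge G\theta-G\,d\theta-\Theta^\sharp(\cdot,0)=:\Psi.$$
Hence $r|\Psi|_r\le CM_N\eps$. The values of $G$ are complex linear and $\theta J=i\theta$, so $\Psi(u'',v)=\dbar_JG(u)\,\theta v$. It follows that $r|\dbar_JG|_r\le CM_N\eps$. Apply Proposition~\ref{Prop::Schauder}~(i) on the balls of radius $r$ with centers in $B_b$. We get $r|dG|_r\le CM_N\eps$ on $B_b$.

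Now make a linear change of the fiber variable:
$$\Omega^+(a,y)=G^{-1}\big(\Omega^\sharp(a,Gy)-(dG)y\big),\qquad\|y\|<\rho^+.$$
We may assume $\rho^+\le r/4$ and $|G-I|_r\le\frac12$. The curvature is $\Theta^+=G^{-1}\Theta^\sharp(a,Gy)$. For smooth data this is the usual transformation law, and in general it follows from Convention~\ref{Conv::Weak}. Moreover,
$$\Omega^++\theta=G^{-1}\big(\Omega^\sharp(a,Gy)-\Omega^\sharp(a,0)-(dG)y\big)$$
vanishes at $y=0$. So $\Omega^+$ is adapted, and Cauchy's estimates give
$$|\Omega^++\theta|_{\rho^+}\le C\frac{\rho^+}rM_N\eps\le CN^{\alpha-1/2}\log^3N\cdot\eps,\qquad|\Theta^+|_{\rho^+}\le CN^\alpha\log^2N\,|\Theta|_\rho.$$
Since $\alpha<\frac12$ and $C$ does not depend on $N$, a large $N$ gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm::Quant}]
Fix $N$ as in Proposition~\ref{Prop::Step}. Let $\rho_0=\min(1/C_0,1/(4N))$ and $\rho_j=N^{-j/2}\rho_0$. Given $n\ge1$, start with the connection of radius $\rho_n$ from Lemma~\ref{Lem::Start}, and apply Proposition~\ref{Prop::Step} $n$ times. At radius $\rho_j$ the curvature is at most $2^{j-n}C_0\eps\rho_j\le\eps$, so each step is allowed. The radius of the base decreases by at most $\sum_{j\ge1}2N\rho_j\le\frac12$ in total. We obtain an adapted connection $\Omega=\Omega^{(n)}$ of radius $\rho_0$ over $B_{1/2}$, with
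\begin{equation}\label{Eqn::Final}
|\Omega+\theta|_{\rho_0}\le\eps,\qquad|\Theta|_{\rho_0}\le2^{-n}\eps.
\end{equation}

Let $r_0=\rho_0/4$. For $z\in B_{r_0}$, solve
$$\partial_\tau Y=\Omega(\tau z,Y)(z),\qquad0\le\tau\le1,\qquad Y|_{\tau=1}=0,$$
and put $\phi_n(z)=Y|_{\tau=0}$. Since $|\Omega|\le2$, the solution stays in $B_{\rho_0/2}$. There $\Omega$, $\partial_y\Omega$ and $\Theta$ are Lipschitz in $y$ and $C^{0,\alpha}$ in $a$. By Gronwall's inequality, $Y$ is $C^{0,\alpha}$ in $z$, uniformly in $n$. We claim that $\phi_n$ is $C^1$ and that
\begin{equation}\label{Eqn::dphi}
d\phi_n(z)v=U(1)\theta(z)v-\int_0^1U(\tau)\,\Theta(\tau z,Y)(v,z)\,\tau\,d\tau.
\end{equation}
Here $U(\tau)\in\Bc(X,X)$ is the propagator from time $\tau$ to time $0$ of the linear equation $\partial_\tau V=\big(\partial_y\Omega(\tau z,Y)(z)\big)V$.

Suppose first that $\Omega$ is smooth. Then $V=\nabla_vY-\tau\,\Omega(\tau z,Y)(v)$ satisfies
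$$\partial_\tau V=\big(\partial_y\Omega(\tau z,Y)(z)\big)V+\tau\,\Theta(\tau z,Y)(v,z),\qquad V(1)=\theta(z)v,\qquad V(0)=d\phi_n(z)v.$$
This gives \eqref{Eqn::dphi}, with $\theta=-\Omega(\cdot,0)$. In general, mollify $\Omega$ in $a$ on a finite-dimensional linear subspace containing $z$ and $v$. The corresponding maps $\phi_n$, and the right sides of \eqref{Eqn::dphi}, converge uniformly on that subspace. So \eqref{Eqn::dphi} holds for directional derivatives. Its right side is continuous in $z$ in the operator norm, which proves the claim.

We have $\phi_n(0)=0$, and $U(1)$ is complex linear. Hence \eqref{Eqn::Final} and \eqref{Eqn::dphi} give
$$\|\phi_n-\id\|_{C^{1,\alpha}(B_{r_0})}\le C\eps,\qquad\sup|\dbar_J\phi_n|\le C2^{-n}\eps.$$
Let $\operatorname{LIM}:\ell^\infty(\mathbb N;X)\to X$ be the weak$^*$ limit in $X^{**}$ along a free ultrafilter, followed by the projection $\pi$. This map is complex linear, has norm at most $\lambda$, and extends the ordinary limit. By Remark~\ref{Rmk::Family}, $\phi=\operatorname{LIM}\phi_n$ satisfies $\|\phi-\id\|_{C^{1,\alpha}}\le C\eps$ and $\dbar_J\phi=\operatorname{LIM}\dbar_J\phi_n=0$.
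\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm::NN}]
Work in a chart centered at $p$, and let $X=(T_pM,J_p)$ with an equivalent complex norm. The map $v\mapsto v-iJ_pv$ identifies $X$ with the $i$-eigenspace of $J_p$ in the complexification $L^1(\mu;\C)$. This subspace is complemented, so $X$ is admissible by Lemma~\ref{Lem::Adm}. Fix $0<\alpha<\min(\beta,\frac12)$. The structures $a\mapsto J(\tau a)$ are formally integrable, and they tend to $i$ in $C^{2,\alpha}(B_1)$ as $\tau\to0$. Theorem~\ref{Thm::Quant} and the inverse function theorem give the chart $\phi$. Transition maps between such charts are $C^1$ with complex linear differentials, so they are holomorphic. This proves (i). Part (ii) is Proposition~\ref{Prop::Schauder}~(ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor::KM}]
As a real space, $L^1(\mu)\times\C^n$ is isomorphic to a real $L^1$ space. Near its origin, define $J$ by requiring that $\theta=(dz,\,dy+Ay)$ satisfy $\theta J=i\theta$. Modulo the components of $\theta$, we have $d(dy+Ay)\equiv(\dbar A+A\wedge A)y=0$. So $\Nc_J=0$ by \eqref{Eqn::Nij}. Compose the chart of Theorem~\ref{Thm::NN} with a suitable complex linear map into $\C^n$. This gives a smooth $J$-holomorphic map $\Phi(z,y)$ with $\partial_y\Phi(0,0)=I$. It is holomorphic in $y$ and satisfies $\dbar_z\Phi=(\partial_y\Phi)Ay$. Hence $G=\partial_y\Phi(\cdot,0)$ satisfies $\dbar G=GA$.
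\end{proof}

\appendix
\section{Schauder Estimates on Banach Spaces}\label{Section::Schauder}

We deduce Proposition~\ref{Prop::Schauder} from the classical estimate in at most two complex variables.

\begin{proof}[Proof of Proposition~\ref{Prop::Schauder}]
(i) We may take $r=1$. Let $\mm$ now denote the distance to the boundary of $B$, and define the weighted norm $\|\cdot\|_1$ on $B$ as in Section~\ref{Section::Enlarge}. We first show that
\begin{equation}\label{Eqn::FlatSchauder}
\|dg\|_1\le C\big(\sup|g|+\|\dbar g\|_1\big).
\end{equation}
Take $x,x'$ with $\|x-x'\|\le\mm(x)/8$, a unit vector $v$, and a unit functional $y^*\in Y^*$. The complex span $E$ of $x'-x$ and $v$ has dimension at most two. By John's theorem it has a Hermitian norm with $\|\cdot\|\le|\cdot|\le\sqrt2\|\cdot\|$. On the Hermitian ball in $x+E$ with center $x$ and radius $\mm(x)/2$, the function $h=y^*\circ g$ satisfies $\Delta h=4\sum_j\partial_{z_j}(\partial_{\bar z_j}h)$. The interior estimate for equations in divergence form \cite[Theorem~8.32]{GT} bounds $dh(x)v$ and $(dh(x)-dh(x'))v$ in terms of $\sup|h|$ and the $C^{0,\alpha}$ norm of $\dbar h$. Scaling and taking suprema gives \eqref{Eqn::FlatSchauder}.

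Now substitute $\dbar g=\dbar_Jg-\frac i2\,dg\circ(J-i)$ in \eqref{Eqn::FlatSchauder}. The norm $\|dg\|_1$ is finite, so the last term can be absorbed when $c$ is small.

(ii) All regularity statements in this part are local. Near a point $a_0$, we replace the complex structure of $X$ by $J(a_0)$ and use an equivalent complex norm. Then (i) applies on small balls, for any exponent $0<\gamma<1$. We claim that for $l\ge1$,
\begin{equation}\label{Eqn::Boot}
g\in C^{1,\gamma},\quad J\in C^{l,\gamma},\quad f:=\dbar_Jg\in C^{l,\gamma}\qquad\Longrightarrow\qquad g\in C^{l+1,\gamma}.
\end{equation}
Let $l=1$, and write $\Delta_hg=g(\cdot+h)-g$ for small $h\in X$. We have $\dbar_J\Delta_hg=\Delta_hf-\frac i2\,dg(\cdot+h)\circ\Delta_hJ$. So by (i), $u=dg$ satisfies $\|\Delta_hu\|_{C^{0,\gamma}}\le C\|h\|$. In particular,
$$|\Delta_h\Delta_{h'}u|\le C\|h\|\,\|h'\|^\gamma.$$
Consecutive terms of the sequence $2^j\Delta_{2^{-j}h}u(x)$ therefore differ by at most $C2^{-j\gamma}\|h\|^{1+\gamma}$. Its limit $u'(x)h$ satisfies $|\Delta_hu(x)-u'(x)h|\le C\|h\|^{1+\gamma}$. The same bounds show that this limit is additive and bounded in $h$, and $\gamma$-H\"older in $x$. So $u\in C^{1,\gamma}$.

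For the induction step, regard $dg$ as a function with values in the complex Banach space of bounded real linear maps $X\to Y$. It satisfies $\dbar_J(\nabla_vg)=\nabla_vf-\frac i2\,dg\circ\nabla_vJ$. Applying \eqref{Eqn::Boot} for $l$, first to $g$ and then to $dg$, gives \eqref{Eqn::Boot} for $l+1$.

Finally, \eqref{Eqn::Boot} with $l=1$ and $\gamma=\alpha$ gives $g\in C^{2,\alpha}\subset C^{1,\beta}$. Then \eqref{Eqn::Boot} with $l=k$ and $\gamma=\beta$ gives $g\in C^{k+1,\beta}$.
\end{proof}

\end{document}
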